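\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\BB}{\mathfrak{B}}

\begin{document}

\title{Toda brackets in semistrict higher categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a family of Toda brackets vanishes in higher categories with strict composition, strict whiskering, and weak units. It follows that the general form of Simpson's weak unit conjecture for higher categories is false in dimension four. As applications, we show that the 4-category of homotopy 3-types has no such model, and that neither does the homotopy 4-category of any nonzero stable $\infty$-category.
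\end{abstract}

\section*{Introduction}

The axioms for a higher category come in three kinds: associativity, interchange, and unit laws. In examples they usually hold only up to higher cells, and one would like to know how many can be turned into equations by passing to an equivalent structure. For bicategories, all of them can. For tricategories, something has to remain weak, and the theorem of Gordon, Power, and Street \cite{gps} shows that interchange is enough.

Simpson \cite{sim} proposed to put the weakness in the units instead. After proving that strict 3-groupoids cannot realize the 3-type of the 2-sphere, he made two conjectures about structures with strict associativity and interchange but only weak units:
\begin{itemize}
\item those in which all cells are weakly invertible realize every homotopy $n$-type, and
\item without the invertibility condition, they represent every weak $n$-category.
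\end{itemize}
We are concerned with the second conjecture.

To make either statement precise, one has to decide which operations survive when the identities are removed. Kock gave one formulation \cite{kock}, and Joyal and Kock \cite{jk} showed that in dimension three weak units account for all braided monoidal categories. Henry \cite{h1,h2} distinguished two further formulations. In the \emph{regular} one, only suitable ball-shaped diagrams have composites. Henry proved the regular conjecture for groupoids, and Chanavat and Hadzihasanovic \cite{ch} proved a result of the same kind for $(\infty,n)$-categories. In the \emph{general} formulation, all the usual compositions are kept, including whiskering. Henry found non-contractible pasting diagrams which prevent his proof from working there, and he left the general form open.

We show that the general form of the second conjecture is false in dimension four. It is enough to look at higher categories whose cells above dimension one are invertible, so that the hom-objects can be regarded as spaces. In such a category, take a morphism $e:x\to y$, a sphere $\alpha$ of morphisms $w\to x$, and a sphere $\beta$ of morphisms $y\to z$. Nullhomotopies of $e\alpha$ and $\beta e$ fit together to give a sphere of morphisms $w\to z$. This is an unpointed version of Toda's bracket \cite{toda}. Our main theorem says that, if the category has a model with strict composition and weak units, then this sphere is nullhomotopic whenever $\alpha$ and $\beta$ have positive dimension. This holds for every choice of the two nullhomotopies. When $\alpha$ and $\beta$ are circles, the bracket lies in $\pi_3$ of a mapping space, so it is visible in a 4-category.

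There are three ingredients in the proof. The first is that a strict functor out of a product of two globes, each of dimension at least two, is freely determined by its restriction to the boundary. The second is that, in a groupoid with weak units, every sphere and every nullhomotopy is represented by globes. The third is that strict associativity assembles the globes representing a bracket into a functor on the boundary of such a product. The product has a contractible classifying space, and so the bracket vanishes.

We apply the theorem to two familiar operations. Whitehead products in mapping spaces are brackets of this type, and this rules out the 4-category of homotopy 3-types. In the presence of zero morphisms, so are most composition products of homotopy classes. This rules out every nonzero stable $\infty$-category, even after truncation to dimension four. Thus the conjecture already fails for chain complexes over a field.

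The argument has two limits. It uses whiskering, so we make no claim about formulations in which that operation is absent, such as Kock's or the regular one. It also places no condition on groupoids, since a bracket is automatically trivial when $e$ is invertible.

Section 1 contains the elementary facts about products of strict $n$-categories on which everything rests. Section 2 defines semistrict models and brackets. In Section 3 we represent spheres and discs by cells, and in Section 4 we prove the main theorem and give the basic counterexample. The applications occupy Sections 5 and 6.

\section{Products and globes in strict $n$-categories}

All higher categories and functors in this section are strict. We regard an $n$-category as an $(n+1)$-category whose top cells are identities. The following observation is standard.

\begin{lemma}\label{axes}
Two functors $A\times A'\to K$ are equal if they agree on $A\times\{a'\}$ and on $\{a\}\times A'$ for all objects $a$ of $A$ and $a'$ of $A'$.
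\end{lemma}
\begin{proof}
They agree on objects. Let $(u,v)$ be a cell of positive dimension, let $b$ be the target object of $u$, and let $a'$ be the source object of $v$. Then $(u,v)$ is the composite of $(u,1_{a'})$ and $(1_b,v)$ along the object $(b,a')$.
\end{proof}

\begin{definition}
The \emph{suspension} $\Sigma A$ has two objects $0,1$, with $\Sigma A(0,1)=A$, with $\Sigma A(1,0)$ empty, and with terminal endomorphism categories. The \emph{$k$-globe} $G_k$ is the $k$-fold suspension of the terminal category. Its \emph{boundary} $\partial G_k\subset G_k$ is the $k$-fold suspension of the empty category.
\end{definition}

A functor out of $G_k$ is a $k$-cell. For $k\geq1$, a functor out of $\partial G_k$ is a pair of parallel $(k-1)$-cells, where any two objects count as parallel.

\begin{lemma}\label{pushout}
Let $k,l\geq2$. Any two functors
\[
G_k\times\partial G_l\to K,\qquad \partial G_k\times G_l\to K
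\]
which agree on $\partial G_k\times\partial G_l$ have a unique common extension to $G_k\times G_l$.
\end{lemma}
\begin{proof}
For any $A$ and $A'$, the product $\Sigma A\times\Sigma A'$ has four objects. Its hom-category from $(0,0)$ to $(1,1)$ is $A\times A'$, and composition through either of the other two objects is an isomorphism onto this hom-category. A functor $\Sigma A\times\Sigma A'\to K$ therefore consists of four objects $c_{ij}$ and four functors
\[
\begin{array}{ll}
f_0:A\to K(c_{00},c_{10}), & f_1:A\to K(c_{01},c_{11}),\\
g_0:A'\to K(c_{00},c_{01}), & g_1:A'\to K(c_{10},c_{11}),
\end{array}
\]
subject to the single equation
\begin{equation}\label{square}
g_1(t)\circ_0 f_0(s)=f_1(s)\circ_0 g_0(t)
\end{equation}
between functors $A\times A'\to K(c_{00},c_{11})$. Here $\circ_0$ is composition along an object.

Take $A=G_{k-1}$ and $A'=G_{l-1}$. The first of the given functors supplies $f_0$ and $f_1$, and the second supplies $g_0$ and $g_1$. They also show that (\ref{square}) holds on $G_{k-1}\times\partial G_{l-1}$ and on $\partial G_{k-1}\times G_{l-1}$. Since $k,l\geq2$, the boundaries $\partial G_{k-1}$ and $\partial G_{l-1}$ contain all the objects of the corresponding globes. By Lemma \ref{axes}, equation (\ref{square}) holds everywhere.
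\end{proof}

We now pass to spaces, which are always compactly generated. The \emph{classifying space} $BA$ of an $n$-category is defined by induction. For $n=0$ it is the discrete space $A$. For $n\geq1$, let $\BB A$ be the topological category with the objects of $A$ and with mapping spaces $B(A(a,b))$, and let $BA$ be the realization of its nerve. At each stage $B$ preserves finite products and disjoint unions, so the next stage makes sense. For an $\omega$-category we take the union of the classifying spaces of its underlying $n$-categories. This is the realization of the multisimplicial nerve, and the other usual nerves give the same homotopy type \cite{am}.

The nerve of $\BB\Sigma A$ is degenerate above dimension one, so $B\Sigma A$ is the unreduced suspension of $BA$. We may therefore identify
\[
(BG_k,\,B\partial G_k)=(D^k,\,S^{k-1}).
\]
The two copies of $G_k$ in $\partial G_{k+1}$ give the two hemispheres of $S^k$.

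\begin{proposition}\label{null}
In the situation of Lemma \ref{pushout}, the induced map
\[
S^{k+l-1}=(D^k\times S^{l-1})\cup(S^{k-1}\times D^l)\longrightarrow BK
\]
is nullhomotopic.
\end{proposition}
\begin{proof}
By that lemma, it extends to $B(G_k\times G_l)=D^k\times D^l$.
\end{proof}

\begin{remark}
The bound on $k$ and $l$ is needed. For $k=l=1$, Lemma \ref{pushout} would say that every square in a category commutes.
\end{remark}

\section{Definitions}

We use Henry's non-unital higher categories \cite{h1,h2}, in which cells of different dimensions can be composed. It is convenient to encode such a structure by adjoining formal identities to it.

\begin{definition}
A cell of a strict $n$-category, $n\leq\omega$, is \emph{positive} if it is an object or is not an identity. An \emph{$n$-semicategory} is a strict $n$-category in which
\begin{itemize}
\item the source and target of a positive cell are positive, and
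\item a composite of two $k$-cells is positive whenever one of them is.
\end{itemize}
A strict functor is \emph{positive} if it preserves positive cells.
\end{definition}

The positive cells are the actual cells of the non-unital structure, and the identities serve only to record whiskering. For objects $a,b$ of an $n$-semicategory $C$, let $C^+(a,b)$ be the full subcategory of $C(a,b)$ on the positive 1-cells. It is an $(n-1)$-semicategory, where $\omega-1=\omega$. It equals $C(a,b)$ unless $a=b$, in which case $C(a,a)$ has one further isolated object $1_a$. Composition restricts to strict functors
\[
C^+(b,c)\times C^+(a,b)\to C^+(a,c),
\]
and whiskering on either side with a positive 1-cell is a positive functor.

\begin{definition}\label{groupoid}
A \emph{semistrict $0$-groupoid} is a set, and an \emph{equivalence} of these is a bijection. For $1\leq m<\omega$, a \emph{semistrict $m$-groupoid} is an $m$-semicategory $A$ such that
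\begin{itemize}
\item each $A^+(a,b)$ is a semistrict $(m-1)$-groupoid,
\item each $A^+(a,a)$ is nonempty, and
\item whiskering on either side with a positive 1-cell is an equivalence between the appropriate $A^+(a,b)$.
\end{itemize}
A positive functor $H:A\to A'$ is an \emph{equivalence} if each $A^+(a,b)\to A'^+(Ha,Hb)$ is an equivalence and each object of $A'$ receives a positive 1-cell from some $Ha$.
\end{definition}

We will need only one property of these groupoids, namely that homotopies in the classifying space come from cells.

\begin{definition}
An $m$-semicategory $A$ \emph{has enough cells} if the following holds for each finite $k$ with $1\leq k\leq m$. Given a positive functor $u:\partial G_k\to A$ and an extension $h:D^k\to BA$ of $Bu$, there is a positive functor $\bar u:G_k\to A$ extending $u$ such that $B\bar u$ is homotopic to $h$ relative to $S^{k-1}$.
\end{definition}

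We prove in Section 3 that semistrict $m$-groupoids have enough cells. For $m=\omega$ we simply call any $\omega$-semicategory with enough cells a semistrict $\omega$-groupoid.

On the weak side, we represent $\infty$-categories by topological categories. An \emph{$(n,1)$-category} is one whose mapping spaces have no homotopy above degree $n-1$; there is no condition for $n=\omega$. These are the weak $n$-categories whose cells above dimension one are invertible. Any $\infty$-category $\D$ has a \emph{homotopy $n$-category} $h_n\D$, obtained by truncating its mapping spaces, and we put $h_\omega\D=\D$.

\begin{definition}\label{model}
Let $\D$ be an $(n,1)$-category. An \emph{$n$-dimensional semistrict model} of $\D$ consists of an $n$-semicategory $C$ and a functor of $\infty$-categories $F:\BB C\to\D$ such that
\begin{itemize}
\item each $C^+(x,y)$ is a semistrict $(n-1)$-groupoid,
\item each map $BC^+(x,y)\to\D(Fx,Fy)$ is a weak equivalence, and
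\item $F$ is essentially surjective.
\end{itemize}
\end{definition}

In other words, the non-unital topological category with mapping spaces $BC^+(x,y)$ is equivalent to $\D$; see \cite{har} for the relation between non-unital and unital $\infty$-categories. The functor $F$ may be a zigzag of topological functors. For $(n,1)$-categories, the general form of Simpson's conjecture asserts that such a model always exists.

\begin{remark}
Weak units are present in any model: one takes a positive 1-cell which $F$ sends to the component of the identity. Imposing further axioms or structure on these units only shrinks the class of models, so our results apply to any such refinement.
\end{remark}

Finally, we define brackets by means of their universal example.

\begin{definition}
For $p,q\geq0$, let $\U_{p,q}$ be the topological category with objects $0,1,2,3$, with only identity endomorphisms, with no morphisms $i\to j$ for $i>j$, and with
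\[
\begin{array}{c}
\U_{p,q}(0,1)=S^p,\qquad \U_{p,q}(1,2)=*,\qquad \U_{p,q}(2,3)=S^q,\\[3pt]
\U_{p,q}(0,2)=D^{p+1},\qquad \U_{p,q}(1,3)=D^{q+1},\\[3pt]
\U_{p,q}(0,3)=(D^{p+1}\times S^q)\cup(S^p\times D^{q+1})=S^{p+q+1}.
\end{array}
\]
Composition is given by the evident inclusions. A \emph{bracket datum of type $(p,q)$} in $\D$ is a functor $\U_{p,q}\to\D$, and its \emph{bracket} is the induced map on $\U_{p,q}(0,3)$.
\end{definition}

The category $\U_{p,q}$ is freely built from the cells of the first five of these spaces. A bracket datum thus consists of objects $w,x,y,z$, a morphism $e:x\to y$, maps
\[
\alpha:S^p\to\D(w,x),\qquad \beta:S^q\to\D(y,z),
\]
and extensions
\[
\Gamma:D^{p+1}\to\D(w,y),\qquad \Delta:D^{q+1}\to\D(x,z)
\]
of $e\alpha$ and $\beta e$, respectively. The bracket $S^{p+q+1}\to\D(w,z)$ sends $(s,t)$ to $\beta(t)\Gamma(s)$ on $D^{p+1}\times S^q$, and to $\Delta(t)\alpha(s)$ on $S^p\times D^{q+1}$. Whether it is nullhomotopic depends only on the natural equivalence class of the functor. In particular, this is unchanged when the datum is deformed continuously.

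\section{Spheres and discs in semistrict groupoids}

In this section we compare the cells of a semistrict groupoid with the homotopies in its classifying space. The first lemma is a form of the standard delooping theorem for non-unital categories (compare \cite{erw}), and we include the short proof. Write $\Omega_{a,b}BA$ for the space of paths from $a$ to $b$. The 1-simplices of the nerve give a canonical map $B(A(a,b))\to\Omega_{a,b}BA$.

\begin{lemma}\label{loops}
Let $m$ be finite.
\begin{enumerate}
\item If $A$ is a semistrict $m$-groupoid and $m\geq1$, then $BA^+(a,b)\to\Omega_{a,b}BA$ is a weak equivalence for all objects $a,b$.
\item An equivalence of semistrict $m$-groupoids induces a weak equivalence of classifying spaces.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being immediate. Fix $a$. On $\BB A$ consider the representable functor $Y(b)=B(A(a,b))$ and its subfunctor $\Phi(b)=BA^+(a,b)$.

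Every component of a mapping space of $\BB A$ contains an identity or a positive 1-cell. By Definition \ref{groupoid} and the second statement for $m-1$, every morphism therefore acts on $\Phi$ by a weak equivalence. Hence $\Phi$ is a local system of spaces on $BA$, and its total space is $\operatorname{hocolim}\Phi$.

Choose a positive 1-cell $f:a\to a$. Precomposition with $f$ is a natural map $Y\to\Phi$, and its restriction to $\Phi$ is a weak equivalence for the same reason as above. So $\operatorname{hocolim}\Phi$ is a homotopy retract of $\operatorname{hocolim}Y$. The latter is contractible because $Y$ is representable. The canonical map $\Phi\to\Omega_{a,-}BA$ is now a map of local systems whose total spaces are both contractible, so it is a weak equivalence on every fibre. This proves the first statement.

By the first statement and the induction hypothesis, an equivalence $A\to A'$ induces weak equivalences on the spaces of paths between objects. It is surjective on components by definition. Since every component of $BA$ contains an object, the second statement follows.
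\end{proof}

\begin{proposition}\label{discs}
Every semistrict $m$-groupoid has enough cells.
\end{proposition}
\begin{proof}
For $m=\omega$ this is the definition. For finite $m$ we use induction, and there is nothing to prove for $m=0$.

A positive functor $u:\partial G_k\to A$ consists of two objects $a,b$ and a positive functor $u':\partial G_{k-1}\to A^+(a,b)$. Positive extensions of $u$ to $G_k$ correspond in the same way to positive extensions of $u'$ to $G_{k-1}$.

On the topological side, $S^{k-1}$ is the unreduced suspension of $B\partial G_{k-1}$, and $Bu$ is adjoint to the composite
\[
B\partial G_{k-1}\xrightarrow{\;Bu'\;}BA^+(a,b)\longrightarrow\Omega_{a,b}BA.
\]
By Lemma \ref{loops}, relative homotopy classes of extensions of $Bu$ to $D^k$ thus correspond to relative homotopy classes of extensions of $Bu'$ to $D^{k-1}$. The two correspondences are compatible with $B$.

If $k=1$, these classes are the components of $BA^+(a,b)$, and each contains a positive 1-cell of $A$. If $k\geq2$, we apply the induction hypothesis to $A^+(a,b)$.
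\end{proof}

\begin{corollary}\label{spheres}
Let $A$ be a semistrict $m$-groupoid, and let $p\leq m$ be finite. Every map $S^p\to BA$ is homotopic to $Bu$ for some positive functor $u:\partial G_{p+1}\to A$.
\end{corollary}
\begin{proof}
For $p=0$, move each of the two points to an object. For $p\geq1$, use induction and the homotopy extension property to make the restriction to the equator come from a positive functor $\partial G_p\to A$. Then apply Proposition \ref{discs} to each hemisphere. This gives two parallel positive $p$-cells, and they define $u$.
\end{proof}

\section{Brackets in semistrict categories}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $n\leq\omega$, and let $\D$ be an $(n,1)$-category with an $n$-dimensional semistrict model. Then every bracket of type $(p,q)$ in $\D$ with $p,q\geq1$ is nullhomotopic.
\end{theorem}
\begin{proof}
If $p+q+1>n-1$, the claim holds because the mapping spaces of $\D$ have no homotopy in that degree. We may therefore assume that $p+1$ and $q+1$ are at most $n-1$.

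Let $F:\BB C\to\D$ be the model. Since $F$ is essentially surjective, the given bracket datum is naturally equivalent to one whose objects lie in the image of $F$. For fixed objects, the space of bracket data is formed from the mapping spaces by taking products, spaces of maps out of spheres and discs, and pullbacks along the fibrations which restrict from a disc to its boundary. Its weak homotopy type is thus preserved by weak equivalences of mapping spaces which respect composition. So it suffices to treat a bracket datum $(e,\alpha,\beta,\Gamma,\Delta)$ in $\BB C$, on objects $w,x,y,z$, all of whose terms take values in the spaces $BC^+(-,-)$.

We deform this datum into one made of cells. First move $e$ along a path to a positive 1-cell. Next use Corollary \ref{spheres} to deform $\alpha$ and $\beta$ into maps $Bu$ and $Bv$, where
\[
u:\partial G_{p+1}\to C^+(w,x),\qquad v:\partial G_{q+1}\to C^+(y,z)
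\]
are positive. During these deformations we carry $\Gamma$ and $\Delta$ along by the homotopy extension property.

The whiskered functors $e\circ_0u$ and $v\circ_0e$ are positive, and $\Gamma$ and $\Delta$ now extend the maps which they induce. By Proposition \ref{discs}, after homotopies relative to the boundary we have $\Gamma=B\bar u$ and $\Delta=B\bar v$, where
\[
\bar u:G_{p+1}\to C^+(w,y),\qquad \bar v:G_{q+1}\to C^+(x,z)
\]
extend $e\circ_0u$ and $v\circ_0e$, respectively.

Composition in $C$ gives two strict functors
\[
\begin{array}{ll}
G_{p+1}\times\partial G_{q+1}\to C^+(w,z), & (s,t)\mapsto v(t)\circ_0\bar u(s),\\[2pt]
\partial G_{p+1}\times G_{q+1}\to C^+(w,z), & (s,t)\mapsto \bar v(t)\circ_0u(s).
\end{array}
\]
They agree on $\partial G_{p+1}\times\partial G_{q+1}$, because
\[
v(t)\circ_0\big(e\circ_0u(s)\big)=\big(v(t)\circ_0e\big)\circ_0u(s).
\]
Composition in $\BB C$ is obtained by applying $B$ to composition in $C$. Hence the map $S^{p+q+1}\to BC^+(w,z)$ induced by these two functors is exactly the bracket. Since $p+1$ and $q+1$ are at least two, Proposition \ref{null} shows that it is nullhomotopic.
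\end{proof}

\begin{corollary}\label{counter}
The $(4,1)$-category $h_4\U_{1,1}$ has no $n$-dimensional semistrict model for any $4\leq n\leq\omega$. In particular, the general form of Simpson's conjecture for weak $4$-categories is false.
\end{corollary}
\begin{proof}
The truncation functor $\U_{1,1}\to h_4\U_{1,1}$ is a bracket datum of type $(1,1)$. Its bracket is the Postnikov map $S^3\to K(\mathbb{Z},3)$, which is not nullhomotopic.
\end{proof}

\begin{remark}
Each nonempty mapping space of this counterexample is equivalent to a point, a circle, or $K(\mathbb{Z},3)$. Each one is therefore the classifying space of a completely strict higher groupoid. The obstruction lies in the composition.
\end{remark}

\begin{remark}
If $e$ is invertible, then $(s,t)\mapsto\Delta(t)\,e^{-1}\,\Gamma(s)$ extends the bracket over $D^{p+1}\times D^{q+1}$, up to homotopy. This is why Theorem \ref{main} places no condition on groupoids.
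\end{remark}

\section{Application: Whitehead products}

The counterexample above was built to contain a bracket. We now show that brackets also occur in naturally arising categories, beginning with the case in which $\alpha$ and $\beta$ are constant.

\begin{theorem}\label{whitehead}
Suppose that $\D$ has a semistrict model, and let $e:x\to y$ be a morphism. Then the Whitehead product
\[
\pi_i\big(\D(x,y),e\big)\times\pi_j\big(\D(x,y),e\big)\to\pi_{i+j-1}\big(\D(x,y),e\big)
\]
is zero for all $i,j\geq2$.
\end{theorem}
\begin{proof}
Represent the two classes by maps $\Gamma:D^i\to\D(x,y)$ and $\Delta:D^j\to\D(x,y)$ which send the boundary spheres to $e$. Put $w=x$ and $z=y$, and let $\alpha$ and $\beta$ be constant at $1_x$ and $1_y$. This is a bracket datum of type $(i-1,j-1)$. Its bracket is $\Gamma(s)$ on $D^i\times S^{j-1}$ and $\Delta(t)$ on $S^{i-1}\times D^j$, which is the definition of the Whitehead product. By Theorem \ref{main} it is freely nullhomotopic, so its based class is zero.
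\end{proof}

\begin{corollary}
Let $Y$ be the $3$-type of $S^2$. Neither of the following $(4,1)$-categories has a semistrict model:
\begin{enumerate}
\item the category with two objects $0,1$, with mapping space $Y$ from $0$ to $1$, and with no other morphisms except identities;
\item the category of homotopy $3$-types, or any full subcategory of it containing $Y$ and the point.
\end{enumerate}
\end{corollary}
\begin{proof}
Each has $Y$ as a mapping space. The Whitehead square of a generator of $\pi_2Y$ is twice a generator of $\pi_3Y\cong\mathbb{Z}$, so it is nonzero.
\end{proof}

\begin{remark}
Joyal and Kock \cite{jk} realize $Y$ itself by a 3-groupoid with strict composition and weak units. The first example shows that this space nevertheless cannot be a hom-object in a semistrict model, where it would be acted on by weak units from both sides.
\end{remark}

\section{Application: stable $\infty$-categories}

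The mapping spaces of a stable $\infty$-category are infinite loop spaces, so Theorem \ref{whitehead} gives no information about them. Here we use brackets in which $e$ is zero.

We say that a topological category $\D$ \emph{has zero morphisms} if its mapping spaces have base points $0$ with $0f=0$ and $f0=0$ for all $f$. Composition then factors through smash products and gives pairings
\[
\pi_i\D(w,y)\times\pi_j\D(y,z)\to\pi_{i+j}\D(w,z)
\]
of homotopy groups based at $0$. Every $\infty$-category with a zero object can be represented in this form.

\begin{proposition}\label{products}
Suppose that $\D$ has zero morphisms and a semistrict model. Then this pairing is zero whenever $i,j\geq1$ and $i+j\geq3$.
\end{proposition}
\begin{proof}
We treat the case $i\geq2$; the case $j\geq2$ is symmetric. Represent the two classes by a map $\Gamma:D^i\to\D(w,y)$ sending the boundary to $0$ and by a based map $\beta:S^j\to\D(y,z)$. Put $x=y$ and $e=0$, and let $\alpha$ and $\Delta$ be constant at $0$. This is a bracket datum of type $(i-1,j)$.

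Its bracket equals $0$ on $S^{i-1}\times D^{j+1}$ and on $D^i\times\{*\}$. It therefore factors as
\[
S^{i+j}\longrightarrow(D^i/S^{i-1})\wedge S^j\longrightarrow\D(w,z).
\]
The first map collapses the complement of an open top-dimensional cell, so it has degree $\pm1$. The second represents the product of the two classes. By Theorem \ref{main}, this product is zero.
\end{proof}

\begin{theorem}
Let $\mathcal{S}$ be a nonzero stable $\infty$-category, and let $4\leq n\leq\omega$. Then $h_n\mathcal{S}$ has no semistrict model.
\end{theorem}
\begin{proof}
In a stable $\infty$-category the shift $[1]$ is an equivalence, and $\pi_i\mathcal{S}(w,y)$ is the group of homotopy classes of maps $w[i]\to y$ \cite[Section 1.1.2]{lur}. Under this identification the pairing is composition, up to sign.

Choose a nonzero object $y$, and put $w=y[-2]$ and $z=y[1]$. The equivalences $w[2]\to y$ and $y[1]\to z$ give classes in $\pi_2\mathcal{S}(w,y)$ and $\pi_1\mathcal{S}(y,z)$. Their product is an equivalence $w[3]\to z$ between nonzero objects, and so it is nonzero.

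For $n\geq4$, passing to $h_n\mathcal{S}$ preserves the zero object, these three homotopy groups, and the pairing. Proposition \ref{products} now applies.
\end{proof}

This covers spectra and the derived $\infty$-category of any nonzero ring. The same proposition gives a counterexample with one object and finite homotopy groups.

\begin{corollary}
There is a one-object $(4,1)$-category with no semistrict model whose endomorphisms form a strictly commutative topological monoid, with $\pi_0,\pi_1,\pi_2,\pi_3$ all of order two.
\end{corollary}
\begin{proof}
Let $K_i$ be the reduced free simplicial $\mathbb{F}_2$-vector space on the simplicial sphere $S^i$, with zero multiplication. Form the simplicial commutative ring
\[
R=(\mathbb{F}_2\oplus K_2)\otimes(\mathbb{F}_2\oplus K_1).
\]
Its homotopy groups are $\mathbb{F}_2$ in degrees $0,1,2,3$ and zero otherwise. The summand $K_2\otimes K_1$ is the reduced free vector space on $S^2\wedge S^1$. The product of the generators of $\pi_2R$ and $\pi_1R$ is represented by the inclusion of this sphere, so it is nonzero. The realization of the multiplicative monoid of $R$ is thus a one-object $(4,1)$-category with zero morphisms, and by Proposition \ref{products} it has no semistrict model.
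\end{proof}

\begin{thebibliography}{99}

\bibitem{am} D. Ara and G. Maltsiniotis, \emph{Comparaison des nerfs $n$-cat\'egoriques}, Algebr. Geom. Topol. 22 (2022).

\bibitem{ch} C. Chanavat and A. Hadzihasanovic, \emph{Semi-strictification of $(\infty,n)$-categories}, preprint, 2025.

\bibitem{erw} J. Ebert and O. Randal-Williams, \emph{Semisimplicial spaces}, Algebr. Geom. Topol. 19 (2019).

\bibitem{gps} R. Gordon, A. J. Power, and R. Street, \emph{Coherence for tricategories}, Mem. Amer. Math. Soc. 117 (1995), no. 558.

\bibitem{har} Y. Harpaz, \emph{Quasi-unital $\infty$-categories}, Algebr. Geom. Topol. 15 (2015).

\bibitem{h1} S. Henry, \emph{Non-unital polygraphs form a presheaf category}, arXiv:1711.00744.

\bibitem{h2} S. Henry, \emph{Regular polygraphs and the Simpson conjecture}, arXiv:1807.02627.

\bibitem{jk} A. Joyal and J. Kock, \emph{Weak units and homotopy 3-types}, Contemp. Math. 431 (2007), 257--276.

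\bibitem{kock} J. Kock, \emph{Weak identity arrows in higher categories}, arXiv:math/0507116.

\bibitem{lur} J. Lurie, \emph{Higher Algebra}, 2017.

\bibitem{sim} C. Simpson, \emph{Homotopy types of strict 3-groupoids}, arXiv:math/9810059.

\bibitem{toda} H. Toda, \emph{Composition Methods in Homotopy Groups of Spheres}, Ann. of Math. Studies 49, Princeton University Press, 1962.

\end{thebibliography}

\end{document}
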